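# Vacuum spacetimes without symmetry that undergo infinitely many BKL bounces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reiterer and Trubowitz constructed formal power series solutions of the vacuum Einstein equations that describe one Belinskii–Khalatnikov–Lifshitz (BKL) bounce and have a spatially homogeneous leading term. We construct exact solutions that undergo infinitely many bounces at every point of an open subset of space and end in a curvature singularity. The construction takes three arbitrary analytic functions of three variables as input. For generic input the spacetime has no local Killing fields. We also show that every nondegenerate analytic inhomogeneous bounce is the leading term of a convergent series of solutions, and that every finite orbit of the inhomogeneous BKL map is followed by exact solutions.

## 1. Introduction

BKL [1] proposed that near a generic spacelike singularity each point of space passes through infinitely many Kasner epochs, separated by bounces. The exponents in the $n$-th epoch are

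$$p(u_n)=\frac{(-u_n,\;1+u_n,\;u_n(1+u_n))}{1+u_n+u_n^2},\qquad u_{n+1}=\begin{cases}u_n-1,&u_n>2,\\ 1/(u_n-1),&1<u_n<2.\end{cases}\tag{1}$$

### Previous results

- For spatially homogeneous spacetimes, infinite oscillation is well understood. See Ringström [4], Béguin [5], Liebscher–Härterich–Webster–Georgi [6], Reiterer–Trubowitz [7], Brehm [8] and Béguin–Dutilleul [9].
- Berger and Moncrief [10] obtained inhomogeneous oscillatory solutions by applying a solution-generating transformation to Bianchi IX metrics. These form a finite-dimensional family and have a Killing field.
- Li [11] proved that a bounce occurs for an open set of data in Gowdy symmetry, where there are two Killing fields.
- Without symmetry, Klinger [12] and Fournodavlos–Luk [13] constructed non-oscillatory vacuum singularities, and Petersen [14] described the linear instability of Kasner spacetimes.
- Reiterer and Trubowitz [2, 3] proved that formal inhomogeneous perturbations of one homogeneous bounce are unobstructed. In [2] they list as open the construction of true one-bounce solutions, the matching of adjacent bounces, and the concatenation of infinitely many.

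To my knowledge, no vacuum solution without Killing fields was known to undergo infinitely many bounces.

### New results

Section 3 defines *Kasner data* $(\beta,\theta,v)$, their *free motion*, the *BKL map* on Kasner data, and the explicit *bounce* joining a datum to its image. Closeness of solutions is measured in the frame variables of Section 2.

An irrational number $u$ is of *Roth type* if for each $\delta>0$ there is $c>0$ with $|u-a/b|\ge cb^{-2-\delta}$ for all integers $a$ and $b\ge1$. Almost every real number has this property, as does every real algebraic irrational.

**Theorem 1.** *Let $u_0>1$ be of Roth type. Let $f,P,\psi$ be real-analytic near $0\in\mathbb R^3$, with $P\,\partial_3f\neq0$ at $0$. There is an open cube $U\ni0$ such that the following holds for all sufficiently small $\lambda_0>0$ and then all sufficiently large $L$.*

*The Kasner datum built from $(f,P,\psi,u_0,\lambda_0)$ in Section 5.2, with $L$ added to each $\beta_a$, has an infinite BKL orbit on $U$. There are a smooth vacuum metric $\mathbf g=-N^2dt^2+g$ on $[0,\infty)\times U$, a division of $[0,\infty)$ into consecutive compact intervals $E_0,J_0,E_1,J_1,\dots$, and numbers $\sqrt L\le T_n\to\infty$, with the following properties.*

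1. *The solution is within $e^{-T_n/3}$ of the $n$-th free motion on $E_n\times U$, and of the $n$-th bounce on $J_n\times U$. On $E_n\times U$ the eigenvalues of $k/\operatorname{tr}k$, where $k$ is the Weingarten map of the slices, are within $e^{-T_n/4}$ of $p(u_n)$.*
2. *The infimum of the Kretschmann scalar over $E_n\times U$ tends to $+\infty$.*
3. *Every causal curve in $\{t\ge\min E_n\}$ has proper length at most $e^{-T_n/5}$. Its projection to $U$ has Euclidean length at most $e^{-T_n/5}$.*
4. *Put $F=1/(P\,\partial_3f)$. If the three functions $(F\partial_3)^j\partial_3F$, $j=0,1,2$, have independent differentials at $0$, then no open subset of the spacetime carries a nonzero Killing field.*

Thus $t=\infty$ is an oscillatory curvature singularity at finite proper time, with particle horizons. The condition in (4) is generic. It says that a polynomial in the 4-jet of $F$ is nonzero, and it holds for $F=1+x^1x^3+\frac12x^2(x^3)^2+\frac1{24}(x^3)^4$.

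The second theorem allows the Kasner exponents to vary in space.

**Theorem 2.** *Consider any germ of an analytic Kasner datum.*

*(a) Suppose the BKL map is defined at this germ. There is a neighbourhood $U$ such that, for every compact interval $J$, the bounce is the constant term of a convergent power series in $(s_2^2,s_3^2)$ on $J\times U$ for which*

$$-\nu^2s_2^2s_3^2e^{-2(\beta_1+\beta_2+\beta_3)}dt^2+e^{-2\beta_1}(\theta^1)^2+s_2^2e^{-2\beta_2}(\theta^2)^2+s_3^2e^{-2\beta_3}(\theta^3)^2$$

*is Ricci-flat for all small $s_2,s_3>0$. Here $\nu$ is the function in Lemma 2.*

*(b) Suppose the BKL map can be applied $n_*\ge1$ times, giving $(\beta_n,\theta_n,v_n)$ for $n\le n_*$. There are analytic functions $q_n$ such that $(\beta_n+Lq_n,\theta_n,v_n)$ is an orbit for every $L$. As $L\to\infty$, exact vacuum solutions on a fixed spatial neighbourhood follow this orbit through all $n_*$ bounces, with error $O(e^{-\sqrt L/3})$.*

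The parameters $s_2,s_3$ scale the frame as in [2, 3]. For analytic data, part (a) therefore strengthens the existence result of [3] in two ways: the leading term need not be homogeneous, and the series converges.

**Scope.** The results are local in space and require analyticity. We construct solutions directly and do not compute the homology groups of [3].

We also do not prove that oscillation is generic. In Theorem 1 the parameter $u_0$ is constant, so there are three free functions rather than the four of the general solution. This restriction is necessary for an infinite BKL orbit on a connected open set. A nonconstant $u_0$ takes rational values, and for those the iteration (1) stops.

**Method.** We first solve the leading-order dynamics for all time. The BKL map loses two derivatives at each step. When $u_0$ is constant, however, the derivative terms are multiplied by the Kasner velocities, and these decay summably. We start near a field of nilpotent matrices whose image is a contact distribution, and show that the orbit stays there. We then correct this orbit to an exact solution by integrating backwards from the singularity.

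The bounce map, including its rotation of the Kasner axes, is due to BKL [1]; see also [2]. The billiard picture and the use of triangular frames come from Damour–Henneaux–Nicolai [15] and Damour–de Buyl [16], whose treatment of the oscillatory case is formal.

## 2. The equations

We write covectors as rows and vectors as columns. The symbols $\cdot$, $\times$, $\nabla$ and $\operatorname{curl}$ refer to the coordinates $x\in\mathbb R^3$. Frame indices are summed only where indicated.

Let $\nu(t,x)>0$ be a prescribed function. For $\mathbf g=-N^2dt^2+g$ put

$$D=\sqrt{\det g},\qquad N=\nu D,\qquad k=-\tfrac1{2N}g^{-1}\dot g,\qquad K=Dk.$$

The standard $3+1$ form of the spatial equations $\mathbf{Ric}_{ij}=0$ becomes

$$\dot g=-2\nu gK,\qquad \dot K=\nu\mathcal R,\qquad \mathcal R=D^2g^{-1}\big(\mathrm{Ric}_g-N^{-1}\mathrm{Hess}_gN\big).\tag{2}$$

The remaining equations are $\mathcal H=\mathcal M=0$. With $\pi=K-(\operatorname{tr}K)I$,

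$$\mathcal H=D^2\mathrm{Scal}_g+(\operatorname{tr}K)^2-\operatorname{tr}K^2,\qquad \mathcal M_j=\partial_i\pi^i_j-\tfrac12\operatorname{tr}(\pi g^{-1}\partial_jg).$$

If (2) holds, the Einstein tensor has energy density $\mathcal H/2D^2$, an equal isotropic pressure, and momentum density $\mathcal M/D$. The contracted Bianchi identity then reads

$$\dot{\mathcal H}=-2\nu^{-1}\partial_i\big(\nu^2D^2g^{ij}\mathcal M_j\big),\qquad \dot{\mathcal M}_j=-\tfrac12\nu^{-1}\partial_j(\nu^2\mathcal H).\tag{3}$$

### Frame variables

Let $\theta^1,\theta^2,\theta^3$ be a *unimodular* coframe, meaning that the matrix $\Theta$ with these rows has determinant one. The dual frame is $X_1=\theta^2\times\theta^3$, and cyclically. Put

$$z_a=e^{-2\beta_a},\qquad \gamma_a=\theta^a\cdot\operatorname{curl}\theta^a.$$

Our unknown is $Y=(\beta,\theta,v,\kappa)$, where $\kappa_{ab}=\kappa_{ba}$ for $a\ne b$, and

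$$g=\sum_az_a(\theta^a)^2,\qquad K=\sum_av_aX_a\otimes\theta^a+\sum_{a\neq b}z_b\kappa_{ab}X_a\otimes\theta^b.$$

In the orthonormal frame $e_a=z_a^{-1/2}X_a$, the matrix of $K$ is symmetric, with entries $v_a$ and $\sqrt{z_az_b}\,\kappa_{ab}$. Also $D^2=z_1z_2z_3$.

**Lemma 1.** *The orthonormal components of $\mathcal R$ have the form*

$$\mathcal R_{aa}=\tfrac12\Big(\gamma_a^2z_a^2-\sum_{b\ne a}\gamma_b^2z_b^2\Big)+\sum_{b<c}z_bz_cA_a^{bc},\qquad \mathcal R_{ab}=\sqrt{z_az_b}\sum_cz_cB^c_{ab}\quad(a\neq b).$$

*Here $A$ and $B$ are universal polynomials in $\theta$ and in the first and second spatial derivatives of $\theta,\beta,\log\nu$. Each monomial contains two derivatives in total. For $b=2,3$,*

$$B^1_{1b}=\theta^b\cdot W,\qquad W=\gamma_1\operatorname{curl}\theta^1+\tfrac12\big(\nabla\gamma_1+\gamma_1\nabla(\log\nu-4\beta_1)\big)\times\theta^1,\tag{4}$$

*and the same holds after cyclic permutation of the indices.*

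*Proof.* Let $\omega^a=\sqrt{z_a}\,\theta^a$, and let $\Gamma_{abc}=g(\nabla^g_{e_a}e_b,e_c)$. Put $m_1=d\omega^1(e_2,e_3)=\gamma_1z_1/D$, and cyclically. Koszul's formula gives

$$\Gamma_{123}=\tfrac12(m_1-m_2-m_3),\qquad \Gamma_{aab}=z_b^{-1/2}\big(d\theta^a(X_a,X_b)+X_b\beta_a\big)\quad(a\ne b),$$

together with the cyclic versions of the first identity.

Each term in the frame formula for $(\mathrm{Ric}-N^{-1}\mathrm{Hess}N)(e_a,e_b)$ has two factors, each a connection coefficient or a frame derivative. All indices other than $a,b$ occur in pairs. After multiplication by $D$, a factor is of one of two kinds.

- A coefficient with three distinct indices is a linear combination of the $\gamma_cz_c$.
- Any other factor has one unpaired index $d$ and carries the weight $D/\sqrt{z_d}$.

Differentiation preserves these weights, because $\nabla z_a=-2z_a\nabla\beta_a$.

For $a=b$, either both factors are of the first kind, or both are of the second kind with the same $d$. The former terms give the usual formula for unimodular Lie groups, namely $\frac12(\gamma_1^2z_1^2-(\gamma_2z_2-\gamma_3z_3)^2)$ for $a=1$. The latter have weight $D^2/z_d$.

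For $(a,b)=(1,2)$, either one factor is of the first kind and the other has $d=3$, or the factors have $d=1$ and $d=2$. The weights are $z_c\sqrt{z_1z_2}$ and $z_3\sqrt{z_1z_2}$ respectively. This proves the stated form. It also shows that $B^1_{12}$ comes only from terms containing $m_1$.

Explicitly,

$$\mathrm{Ric}_{12}=e_3\Gamma_{123}-e_1\Gamma_{323}+\Gamma_{313}(\Gamma_{121}-\Gamma_{323})+(m_3-m_1)\Gamma_{113}+m_2\Gamma_{223},$$

$$(\mathrm{Hess}N)_{12}=e_1e_2N-\Gamma_{121}e_1N-\Gamma_{123}e_3N.$$

The terms of $\mathrm{Ric}_{12}-N^{-1}(\mathrm{Hess}N)_{12}$ containing $m_1$ sum to $\frac1{2N}e_3(Nm_1)-m_1\Gamma_{113}$. Hence

$$z_1B^1_{12}=\tfrac1{2\nu}X_3(\nu\gamma_1z_1)+\gamma_1z_1\big(d\theta^1(X_3,X_1)-X_3\beta_1\big).$$

Now use $X_3h=\theta^2\cdot(\nabla h\times\theta^1)$ and $d\theta^1(X_3,X_1)=\theta^2\cdot\operatorname{curl}\theta^1$. This gives (4) for $b=2$. For $b=3$, replace $(\theta^2,\theta^3)$ by $(\theta^3,-\theta^2)$. ∎

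We shall solve the system

$$\begin{aligned}\dot\beta_a&=\nu v_a,&\dot\theta^a&=-\nu\sum_{b\ne a}z_b\kappa_{ab}\theta^b,\\ \dot v_a&=\nu\mathcal R_{aa},&\dot\kappa_{ab}&=\nu\Big((v_a+v_b)\kappa_{ab}+\sum_cz_cB^c_{ab}\Big).\end{aligned}\tag{E}$$

It preserves unimodularity and implies (2). Indeed, let $\hat K$ be the orthonormal matrix of $K$. The first line says $\dot\omega=-\nu\hat K\omega$, and the second says $\partial_t\hat K=\nu(\mathcal R_{ab})$. The motion of the frame contributes the commutator $[\hat K,\hat K]=0$ to $\dot K$.

In these variables

$$\mathcal M_j=\partial_i\pi^i_j-\operatorname{tr}(K\Theta^{-1}\partial_j\Theta)+\sum_a\pi_a\partial_j\beta_a,\qquad \pi_a=v_a-\operatorname{tr}K.\tag{5}$$

The proof of Lemma 1 also shows that $D^2\mathrm{Scal}_g$ is a quadratic form in $z$. Moreover

$$D^2g^{-1}=z_2z_3X_1\otimes X_1+z_3z_1X_2\otimes X_2+z_1z_2X_3\otimes X_3.\tag{6}$$

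Thus (E), $\mathcal H$ and $\mathcal M$ are polynomial in $z$, and undifferentiated $\beta$ enters only through $z$.

Setting $z_2=z_3=0$ gives the *bounce system* and its constraints. Setting all $z_a=0$ gives the *free system*, whose constraints we denote by $\mathcal H^0,\mathcal M^0$.

Once time derivatives are replaced using (E), the equations (3) are identities between spatial jets. Adding large constants to some of the $\beta_a$ sends those $z_a$ to zero and changes nothing else. By (6), both reduced systems therefore satisfy

$$\dot{\mathcal H}=0,\qquad \dot{\mathcal M}=-\tfrac12\nu^{-1}d(\nu^2\mathcal H)\tag{7}$$

for their own constraints.

## 3. Kasner data and bounces

A *Kasner datum* is a real-analytic triple $(\beta,\theta,v)$ such that $\theta$ is unimodular, the $v_a$ are distinct with positive sum, and $\mathcal H^0=\mathcal M^0=0$. Its matrix is $K=\sum v_aX_a\otimes\theta^a$. Since $\mathcal H^0=(\sum v_a)^2-\sum v_a^2$, the triple $v$ is a permutation of

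$$\lambda\,(-1,\;1+1/u,\;1+u),\qquad \lambda>0,\quad u>1.\tag{8}$$

A *free motion* of the datum is $(\beta+\tau v,\theta,v,0)$, where $\tau(t,x)$ satisfies $\dot\tau=\nu$. It solves the free system. Changing $\beta$ by a function times $v$ preserves $\mathcal H^0=\mathcal M^0=0$, by (7).

Relabel cyclically so that $v_1=-\lambda$, and let $b\in\{2,3\}$. The *BKL map* is defined when $\gamma_1\neq0$ and $u\ne2$. Put

$$y=\frac{2\lambda}{\gamma_1},\qquad V=2y\operatorname{curl}\theta^1+\nabla y\times\theta^1,\qquad \sigma_b=\frac{\theta^b\cdot V}{v_b-3\lambda},\qquad \ell=\tfrac12\log\frac{|\gamma_1|}{4\lambda}.$$

On complex domains, $|\gamma_1|$ in these formulas means the holomorphic extension $\pm\gamma_1$. The map is

$$v_1^+=\lambda,\quad v_b^+=v_b-2\lambda,\quad \theta^1_+=\theta^1,\quad\theta^b_+=\theta^b+\sigma_b\theta^1,\quad \beta^+=\beta+\frac{\beta_1-\ell}{\lambda}\,v.\tag{9}$$

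It changes $u$ according to (1), and changes $\lambda$ to $\lambda(1-1/u)$. Since $\theta^1\cdot V=4\lambda$, the new matrix is

$$K^+=K-2\lambda I+V\otimes\theta^1,\tag{10}$$

as one checks by applying the covectors $\theta^a_+$.

The expression $V\otimes\theta^1$ is unchanged when $\theta^1$ is multiplied by a nonvanishing function $h$. Indeed, $\gamma_1$ becomes $h^2\gamma_1$ and $V$ becomes $V/h$. So $K^+$ depends only on $K$.

**Lemma 2 (the bounce).** *Let $\nu=1/(2\lambda)$ and $\chi=\frac12(1+\tanh t)$. The following functions solve the bounce system and its constraints:*

$$\begin{aligned}\bar v_1&=\lambda\tanh t,&\bar v_b&=v_b-2\lambda\chi,\\ \bar\beta_1&=\ell+\tfrac12\log(2\cosh t),&\bar\beta_b&=\beta_b^++\nu(v_b-\lambda)t-\tfrac12\log(2\cosh t),\\ \bar\theta^1&=\theta^1,&\bar\theta^b&=\theta^b+\chi\sigma_b\theta^1,\\ \bar\kappa_{1b}&=-\tfrac12|\gamma_1|\sigma_b\operatorname{sech}t,&\bar\kappa_{23}&=-\int_t^\infty e^{-\int_t^{t'}\nu(\bar v_2+\bar v_3)}\,(\nu\bar z_1B^1_{23})(t')\,dt'.\end{aligned}$$

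*This solution differs by $O((1+t^2)e^{-|t|})$ from $(\beta^++\nu tv,\theta,v,0)$ for $t\le0$, and from $(\beta^++\nu tv^+,\theta_+,v^+,0)$ for $t\ge0$. The triple (9) is a Kasner datum.*

*Proof.* We have $\nu\bar z_1=\operatorname{sech}t/|\gamma_1|$ and $\dot\chi=\frac12\operatorname{sech}^2t$. The equations for $\beta$, $v$ and $\theta$ follow by substitution.

Since $\nu\bar z_1^2\gamma_1=y\operatorname{sech}^2t$, formula (4) gives $W=\gamma_1^2V/(4\lambda)$. After division by $|\gamma_1|\operatorname{sech}t/(4\lambda)$, the equation for $\kappa_{1b}$ becomes

$$2\lambda\sigma_b\tanh t=-(v_b-\lambda)\sigma_b+\theta^b\cdot V+4\lambda\chi\sigma_b.$$

This is the definition of $\sigma_b$.

For $\kappa_{23}$, note that $\nu(\bar v_2+\bar v_3)=\nu(v_2^++v_3^+)+\dot\chi/\chi$, and that the first term is positive. So the exponential in the integral is at most $\chi(t)/\chi(t')$. Also $B^1_{23}=O(1+t^2)$ and $\operatorname{sech}t/\chi=2e^{-t}$. The integral therefore converges, solves its equation, and is $O((1+t^2)\operatorname{sech}t)$. The other asymptotics are immediate.

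These estimates also hold on complex domains where $\operatorname{Re}\nu(v_2^++v_3^+)\ge0$, and hence for spatial derivatives. Their constants are polynomial in bounds for $\lambda^{\pm1},\gamma_1^{\pm1},\sigma_b,\theta,v,\nabla\beta^+$ and finitely many derivatives.

By (7), $\mathcal H$ is constant in time. It tends to zero as $t\to-\infty$, so it vanishes. Then $\mathcal M$ is constant in time too. Letting $t\to\pm\infty$ shows that $\mathcal M^0$ has the same value before and after the map (9), and this value is zero. ∎

The equality of the two values of $\mathcal M^0$ did not use the assumption that the first is zero.

## 4. Stability on one interval

Let $\Omega_r=\{x\in\mathbb C^3:|x^j|<r\}$. For $h=\sum h_\alpha x^\alpha$ put $\|h\|_r=\sum|h_\alpha|r^{|\alpha|}$. This norm is submultiplicative and dominates the supremum on $\Omega_r$. It is bounded by a constant times the supremum on any fixed larger polydisc. Finally,

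$$\|\nabla h\|_r:=\sum_j\|\partial_jh\|_r=\partial_r\|h\|_r.\tag{11}$$

We need a quantitative variant of the abstract Cauchy–Kovalevskaya theorem [17].

**Lemma 3.** *Let $0<\delta<r\le1$. On $0\le t\le T$ consider*

$$\dot Z=\Lambda Z+\mathcal F_0(Z)+\sum_{j=1}^3\mathcal F_j(Z)\partial_jZ,$$

*where the matrix $\Lambda(t,x)$ and the functions $\mathcal F_j(t,x,Z)$ are continuous in $t$ and holomorphic in the other variables. Suppose the propagator of $\Lambda$ satisfies $\|\Phi(t,t')\|_r+\|\nabla\Phi(t,t')\|_r\le G$ for $t\ge t'$. Suppose that, for each $r'\le r$, on the ball $\|Z\|_{r'}\le\rho$:*

- *$\mathcal F_0$ is $\mu$-Lipschitz and $\|\mathcal F_0(0)\|_{r'}\le e$;*
- *for $j\ge1$, $\mathcal F_j$ is bounded by $\mu$ and is $(\mu/\rho)$-Lipschitz.*

*If $18G\mu T\le\delta$ and $e_*:=6G(\|Z(0)\|_r+Te)\le\rho$, then there is a solution with $\|Z(t)\|_{r-\delta}\le e_*$.*

*Proof.* Put $r(t)=r-\delta t/T$. Use the Banach space of power series with continuous coefficients and finite norm

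$$[Z]=\sup_t\|Z(t)\|_{r(t)}+\frac\delta T\int_0^T\|\nabla Z(t)\|_{r(t)}\,dt.$$

By (11), $\frac\delta T\int_{t'}^T\|\nabla h\|_{r(t)}\,dt\le\|h\|_{r(t')}$ for time-independent $h$. So the function $\Phi(t,t')h$ on $t\geq t'$ has norm at most $3G\|h\|_{r(t')}$.

On the ball $[Z]\le\rho$, the nonlinearity is Lipschitz into the norm $\int_0^T\|\cdot\|_{r(t)}\,dt$, with constant $\mu T(1+2/\delta)\le3\mu T/\delta$. The Duhamel map is therefore $\frac12$-Lipschitz. It sends $0$ to an element of norm at most $e_*/2$. The contraction principle applies. ∎

For a linear system no smallness of $Z$ is needed, and the estimate holds for every solution of finite norm.

Fix $R\le1/8$. A *model* $\bar Y$ is a free motion or a bounce, with its function $\nu$, restricted to a compact time interval $J$. We say it has *size* $M\ge2$ and *defect* $\varepsilon$ if it is holomorphic on $\Omega_{5R}$ and the following hold on $J\times\Omega_{5R}$.

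- The quantities $|J|$, $|\nu|^{\pm1}$, $|\bar Y|$, $|\bar z_a|$, and for a bounce also $|1/\gamma_1|$, are at most $M$.
- $\operatorname{Re}\nu(\bar v_a+\bar v_b)\ge0$ for $a\neq b$.
- Those $\bar z_a$ that are set to zero in the reduced system have modulus at most $\varepsilon$.

The next lemma says that the loss on one interval is only polynomial in $M$.

**Lemma 4.** *There is $C_0=C_0(R)\geq2$ with the following property. Take a model of size $M$ and defect $\varepsilon$, and let $3R+R/M\le r\le4R$. Let unimodular data be given at the right endpoint $t_+$ of $J$, with*

$$e:=\varepsilon+\|Y(t_+)-\bar Y(t_+)\|_r\le M^{-C_0}.$$

*Then (E) has a solution on $J$ with these data, and*

$$\|Y(t)-\bar Y(t)\|_{r-R/M}\le M^{C_0}e.\tag{12}$$

*For $R\le r'\le2R$, its constraints satisfy*

$$\|(\mathcal H,\mathcal M)(t)\|_{r'-R/M}\le M^{C_0}\|(\mathcal H,\mathcal M)(t_+)\|_{r'}.\tag{13}$$

*Proof.* Constants $C$ in this proof depend only on $R$. Split $w=Y-\bar Y$ into four blocks:

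$$w_1=\Delta\theta^1,\quad w_2=(\Delta\beta,\Delta v),\quad w_3=(\Delta\theta^b,\Delta\kappa_{1b})_{b=2,3},\quad w_4=\Delta\kappa_{23}.$$

By Lemma 1, in the reduced system each block depends only on itself, undifferentiated, and on earlier blocks and their derivatives. Here it matters that $W$ depends only on $\theta^1$, $\beta_1$ and $\nu$. Thus

$$\dot w=\Lambda w+\mathcal Lw+\mathcal Q(w)+\mathcal E(w),\tag{14}$$

where:

- $\Lambda$ is a block-diagonal matrix;
- $\mathcal L$ is a strictly block lower triangular linear differential operator;
- $\mathcal Q$ vanishes to second order at $w=0$;
- $\mathcal E$ consists of the terms omitted from the reduced system.

Write $w'=(\Delta\beta,\Delta\theta)$. All terms are polynomial in $w$, $\nabla w'$, $\nabla^2w'$ and $e^{-2\Delta\beta_a}$, and are affine in $\nabla^2w'$. The equations for $w'$ contain no spatial derivatives. The coefficients have $\|\cdot\|_{4R}$-norm at most $M^C$, and those of $\mathcal E$ have norm at most $M^C\varepsilon$.

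*Step 1. The backward propagator of $\Lambda$ is bounded by $M^C$ on $\Omega_{5R}$.*

For a free motion, the nontrivial equations are $\Delta\dot\beta=\nu\Delta v$ and $\Delta\dot\kappa_{ab}=\nu(\bar v_a+\bar v_b)\Delta\kappa_{ab}$. The claim follows from the sign condition.

For a bounce, the first block is zero, and the fourth is handled by the sign condition. In the second block, $\Delta v_1+\Delta v_b$ is constant and

$$\Delta\ddot\beta_1=-2\operatorname{sech}^2t\,\Delta\beta_1.$$

This equation has the solutions $\tanh t$ and $t\tanh t-1$, with Wronskian one. Its propagator therefore grows at most linearly in the length of the interval.

The third block is

$$\Delta\dot\theta^b=-\nu\bar z_1\Delta\kappa_{1b}\,\theta^1,\qquad \Delta\dot\kappa_{1b}=\nu(\bar v_1+\bar v_b)\Delta\kappa_{1b}+\nu\bar z_1W\cdot\Delta\theta^b.$$

Put $\xi=W\cdot\Delta\theta^b/\gamma_1$. Since $W\cdot\theta^1=\gamma_1^2$ and $\nu\bar z_1\gamma_1=\pm\operatorname{sech}t$,

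$$\dot\xi=\mp\operatorname{sech}t\,\Delta\kappa_{1b},\qquad \Delta\dot\kappa_{1b}=\nu(\bar v_1+\bar v_b)\Delta\kappa_{1b}\pm\operatorname{sech}t\,\xi.$$

So $|\xi|^2+|\Delta\kappa_{1b}|^2$ is nondecreasing in $t$. This bounds $\Delta\kappa_{1b}$ backwards in time, and one integration bounds $\Delta\theta^b$.

Cauchy's estimates now give $G\le M^C$ in Lemma 3, with time reversed.

*Step 2. Rescaling.*

For $0<\eta<1$ put $\tilde w_j=\eta^{2j}w_j$. This leaves $\Lambda$ unchanged and multiplies each entry of $\mathcal L$ by at most $\eta^2$.

Introduce the extra unknown $p=\eta\nabla\tilde w'$. In (14) replace $\nabla\tilde w'$ by $p/\eta$ and $\nabla^2\tilde w'$ by $\nabla p/\eta$. Evolve $p$ by $\eta$ times the gradient of the right side of the equation for $\tilde w'$. This preserves the relation $p=\eta\nabla\tilde w'$.

The system for $Z=(\tilde w,p)$ has the form in Lemma 3, with linear part $\operatorname{diag}(\Lambda,0)$. For $\rho\le\eta^{10}$ the bounds on the nonlinearity hold with

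$$\mu=M^C\big(\eta+\eta^{-C}(\rho+\varepsilon)\big),\qquad \|\mathcal F_0(0)\|\le M^C\eta^{-C}\varepsilon.$$

At radius $r-R/(2M)$, the data for $Z$ have norm at most $CMe$. Take $\delta=R/(2M)$. Choose $\eta$ and then $\rho$ to be sufficiently large negative powers of $M$, and then choose $C_0$ large. Lemma 3 gives (12).

*Step 3. Constraints.*

By (6), $\|D^2g^{-1}\|_{3R}\le M^C\varepsilon$. So (3) is a linear first-order system for $(\mathcal H,\eta\mathcal M)$ whose coefficients are at most $M^C(\eta+\varepsilon/\eta)$ at radius $2R$. Lemma 3 with $\Lambda=0$ gives (13), after decreasing $\eta$ and increasing $C_0$ if necessary. ∎

Three further facts follow from the proof.

- Real data give real solutions, because the Picard iterates are real.
- If $z_2,z_3$ are multiplied by small complex parameters, and the data are holomorphic in them, then so is the solution. It is a uniform limit of holomorphic iterates.
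- The lemma holds forwards in time if $M$ also bounds the forward propagator of $\Lambda$.

## 5. Infinite orbits of the BKL map

In this section and the next, $u_n$ and $\lambda_n$ are constant in space. They satisfy (1) and $\lambda_{n+1}=\lambda_n(1-1/u_n)$.

### 5.1 Arithmetic

Put $H_n=\prod_{j<n}(1+1/u_j)$. Call a sequence *slow* if it is $O(H_n^\delta)$ for every $\delta>0$.

**Lemma 5.** *The sequences $n$, $u_n$ and $|\log\lambda_n|$ are slow. Partial sums of slow sequences are slow. Moreover $\lambda_n\le\lambda_0/H_n$, and $\sum H_n^{-\delta}<\infty$ for every $\delta>0$.*

*Proof.* Write $u_0=[d_0;d_1,d_2,\dots]$. The sequence $u_n$ splits into consecutive runs. The $j$-th run is $d_j+x_j,\dots,1+x_j$, with $0<x_j<1$. Across this run $H$ is multiplied by

$$1+\frac{d_j}{1+x_j}\ge\sqrt{1+d_j}.$$

If $n$ lies in run $j$, then $H_n^2\ge\prod_{i<j}(1+d_i)$. This product is at least $2^j$, and at least the denominator of $[d_0;\dots,d_{j-1}]$. The Roth condition therefore gives $\max_{i\le j}d_i=O(H_n^\delta)$ for every $\delta>0$.

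Since $u_n<d_j+1$ and $n<\sum_{i\le j}d_i$, both $u_n$ and $n$ are slow. The claims about partial sums and $\sum H_n^{-\delta}$ follow, because $H_n$ increases.

Finally,

$$\frac1{2u_{n+1}}\le1-\frac1{u_n}\le\Big(1+\frac1{u_n}\Big)^{-1}$$

gives both claims about $\lambda_n$. ∎

### 5.2 The initial datum

Let $v=\lambda_0(-1,1+1/u_0,1+u_0)$ and $\phi=\int_0^{x^3}P\,\partial_3f\,dx^3$. Define

$$K=\begin{pmatrix}v_1-fP&(v_1-v_2)f-f^2P&0\\P&v_2+fP&0\\K^3_1&K^3_2&v_3\end{pmatrix},$$

where, for $j=1,2$,

$$K^3_j=\delta_{j2}-\int_0^{x^3}\big(\partial_1K^1_j+\partial_2K^2_j-P\,\partial_jf+\partial_j\phi\big)\,dx^3.$$

Let $\Xi$ be the matrix with rows $dx^1+f\,dx^2$, $dx^2$, $dx^3$. Then

$$\tilde K:=\Xi K\Xi^{-1}=\begin{pmatrix}v_1&0&0\\P&v_2&0\\K^3_1&Q&v_3\end{pmatrix},\qquad Q=K^3_2-fK^3_1,\qquad Q(0)=1.$$

There is a unique lower unitriangular matrix $S$ with $S\tilde KS^{-1}=\operatorname{diag}(v)$. Let $\theta^a$ be the rows of $\Theta=S\Xi$. They form a unimodular eigencoframe of $K$, with

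$$\theta^1=dx^1+f\,dx^2,\qquad \theta^2\ \text{proportional to}\ dx^1+\tilde f\,dx^2,\qquad \tilde f=f+\frac{v_2-v_1}P.\tag{15}$$

Finally, put

$$\beta_1=0,\qquad\beta_2=\psi,\qquad\beta_3=-\frac{\phi+(v_1+v_3)\psi}{v_1+v_2},$$

so that $\sum\pi_a\beta_a=\phi$.

The matrix $dS\,S^{-1}$ is strictly lower triangular, so

$$\operatorname{tr}(K\Theta^{-1}d\Theta)=\operatorname{tr}(\tilde K\,d\Xi\,\Xi^{-1})=P\,df.$$

By (5), $\mathcal M^0_j=\partial_iK^i_j-P\,\partial_jf+\partial_j\phi$. This vanishes by construction, so we have a Kasner datum.

### 5.3 The orbit

From now on $(\beta_n,\theta_n,v_n)$ denotes the $n$-th iterate of this datum, with components $\beta_{n,a}$ and $v_{n,a}$, and with matrix $K_n$. Let $i_n$ be the index of the negative component of $v_n$. Let $\ell_n$ be the corresponding function $\ell$.

**Proposition 6.** *There is $R>0$ such that, for small $\lambda_0$, all iterates exist and are holomorphic on $\Omega_{7R}$. The suprema over $\Omega_{6R}$ of $\log|\Theta_n^{\pm1}|$ and of $|\ell_n|$ are slow.*

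*Proof.* The matrix $K_0$ is affine in $\lambda_0$. Let $K_*$ be its value at $\lambda_0=0$. The cross product of the first two columns of $K_*$ is

$$\zeta_*=PQ\,(1,f,0),\qquad\text{and}\qquad \zeta_*\cdot\operatorname{curl}\zeta_*=-P^2Q^2\,\partial_3f.$$

Choose $R\le1/8$ so that all the data are holomorphic, and the last expression is nonzero, on a neighbourhood of $\overline{\Omega_{8R}}$.

Put $r_0=8R$ and $r_{n+1}=r_n-\lambda_n^{1/3}$. By Lemma 5, $\sum\lambda_n^{1/3}\le C\lambda_0^{1/3}$. Hence $r_n\ge7R$ for small $\lambda_0$. We show by induction that

$$\|K_n-K_*\|_{C^1(\Omega_{r_n})}\le\delta_0,\tag{16}$$

for a small constant $\delta_0$ depending only on $K_*$ and $R$.

Let $\zeta_n$ be the cross product of the first two columns of $K_n+\lambda_nI$. This matrix is singular, so $\zeta_nK_n=-\lambda_n\zeta_n$. Under (16), $\zeta_n$ is $C^1$-close to $\zeta_*$. Thus $|\zeta_n|$ and $|\zeta_n\cdot\operatorname{curl}\zeta_n|$ are bounded above and below by positive constants.

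The eigenvalue $-\lambda_n$ is simple, so $\theta_n^{i_n}$ is a nonvanishing multiple of $\zeta_n$. The next BKL step is therefore defined. We may use $\zeta_n$ in (10). Writing $\gamma=\zeta_n\cdot\operatorname{curl}\zeta_n$, and using that $\lambda_n$ is constant, we get

$$K_{n+1}-K_n=\lambda_n\Big(-2I+\big(4\gamma^{-1}\operatorname{curl}\zeta_n+2\nabla(\gamma^{-1})\times\zeta_n\big)\otimes\zeta_n\Big).$$

Cauchy's estimates give

$$\|K_{n+1}-K_n\|_{C^1(\Omega_{r_{n+1}})}\le C\lambda_n(r_n-r_{n+1})^{-2}=C\lambda_n^{1/3},$$

with $C$ independent of $n$ and $\lambda_0$. These increments sum to $O(\lambda_0^{1/3})$, and $K_0-K_*=O(\lambda_0)$. This closes the induction for small $\lambda_0$.

By (8), the gaps between the components of $v_n$ are at least $\lambda_{n+1}$. For $b\neq i_n$, formulas (9) and (10) give

$$\theta^b_{n+1}-\theta^b_n=\frac{\theta^b_n(K_{n+1}-K_n+2\lambda_nI)}{v_{n+1,b}-v_{n+1,i_n}}.$$

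Hence $|\Theta_{n+1}|\le(1+C/\lambda_{n+2})|\Theta_n|$. Lemma 5 shows that $\sup\log|\Theta_n|$ is slow, and unimodularity gives the same for $\Theta_n^{-1}$.

It follows that the factor relating $\theta_n^{i_n}$ to $\zeta_n$, and its inverse, are bounded by the exponential of a slow sequence. So $\sup_{\Omega_{7R}}|\operatorname{Re}\ell_n|$ is slow. Since $\ell_n(0)$ is real, the Borel–Carathéodory inequality gives the bound for $|\ell_n|$ on $\Omega_{6R}$. ∎

Fix $\lambda_0$. Constants may now depend on it, but not on $n$ or $L$.

Replace $\beta_0$ by $\beta_0+L(1,1,1)$. By (9), this leaves $\theta_n$, $v_n$ and $\ell_n$ unchanged. It replaces $\beta_n$ by $\beta_n^L=\beta_n+Lq_n$, where

$$q_0=(1,1,1),\qquad q_{n+1}=q_n+h_nv_n/\lambda_n,\qquad h_n=q_{n,i_n}.\tag{17}$$

**Lemma 7.** *We have $\beta^L_{n+1,i_n}=\ell_n$. For $b\ne i_{n-1}$, and for all $b$ when $n=0$,*

$$q_{n,b}\ge H_n,\qquad |\beta_{n,b}|\le Cq_{n,b}\quad\text{on }\Omega_{6R}.$$

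*In particular $h_n\ge H_n$. The sequence $\log|q_n|$ is slow.*

*Proof.* The first statement follows from (9), and $q_{n+1,i_n}=0$. For $b\ne i_n$,

$$1+1/u_n\le v_{n,b}/\lambda_n\le1+u_n.$$

Since $i_n\neq i_{n-1}$, induction gives the lower bound on $q_{n,b}$. It also gives $\max_aq_{n+1,a}\le(2+u_n)\max_aq_{n,a}$, so $\log|q_n|$ is slow.

Suppose the bound on $\beta_{n,b}$ holds with constant $C_n$, and put $\ell_{-1}=0$. For $b\neq i_n$, (9) gives

$$|\beta_{n+1,b}|\le C_nq_{n,b}+|\ell_{n-1}|+\frac{v_{n,b}}{\lambda_n}\big(C_nh_n+|\ell_n|\big)\le\Big(C_n+\frac{|\ell_{n-1}|+|\ell_n|}{H_n}\Big)q_{n+1,b}.$$

The increments of $C_n$ are summable by Lemma 5 and Proposition 6. ∎

## 6. Proof of Theorem 1

### 6.1 The chain of models

Put $T_n=\sqrt{LH_n}$, $T_{-1}=0$ and $\lambda_{-1}=\lambda_0$. Let $J_n$ be a translate of $[-T_n,T_n]$. On it take $\nu=1/(2\lambda_n)$ and the bounce of $(\beta_n^L,\theta_n,v_n)$.

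We have $\beta^L_{n+1}=\beta^L_n+\tau_nv_n$, where

$$\lambda_n\tau_n=\beta^L_{n,i_n}-\ell_n=h_n(L+O(1)).$$

The part of this displacement not covered by the adjacent bounces is

$$\tau_n'=\tau_n-\frac{T_{n-1}}{2\lambda_{n-1}}-\frac{T_n}{2\lambda_n}=\frac{Lh_n}{\lambda_n}\big(1+O(L^{-1/2})\big).$$

Fix a smooth nondecreasing function $\varphi$ on $[0,1]$ that equals $0$ on $[0,\frac14]$, equals $1$ on $[\frac34,1]$, and has integral $\frac12$. Let $E_n$ be a translate of $[0,1]$. On it put

$$\nu=\frac{1-\varphi}{2\lambda_{n-1}}+\frac{\varphi}{2\lambda_n}+\dot\varphi\,\Big(\tau_n'-\frac1{4\lambda_{n-1}}-\frac1{4\lambda_n}\Big),$$

and take the free motion with

$$\bar\beta=\beta_n^L+\Big(\frac{T_{n-1}}{2\lambda_{n-1}}+\int_0^t\nu\Big)v_n.$$

Then $\int_0^1\nu=\tau_n'$. So this free motion joins the outgoing asymptote of bounce $n-1$ exactly to the incoming asymptote of bounce $n$.

Place the intervals in the order $E_0,J_0,E_1,\dots$. The function $\nu$ is smooth on $[0,\infty)$, and $\operatorname{Re}\nu\ge1/(2\lambda_0)$ for large $L$. The sign conditions for models hold, because the sums $\bar v_a+\bar v_b$ are real and positive.

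*Sizes.* By Lemmas 2, 5 and 7 and Proposition 6, both models at stage $n$ have size $M_n=Le^{c_n}$, for a slow sequence $c_n\ge n$ independent of $L$. For large $L$ we have $\sum M_n^{-1}\le\frac12$, and

$$\sup_n\frac1{T_n}\sum_{j\le n}\log M_j=O\Big(\frac{\log L}{\sqrt L}\Big).\tag{18}$$

Thus any fixed power of $M_0\cdots M_n$ is at most $e^{T_n/100}$, for all $n$, once $L$ is large. We use this repeatedly.

*Defects.* Both models have defect $\varepsilon_n=e^{-T_n/2}$. On $J_n$, for $b\neq i_n$, Lemma 7 gives

$$\operatorname{Re}\bar\beta_b\ge(L-C)H_{n+1}-(1+u_n)T_n\ge T_n.$$

The same bound holds for the two asymptotes at the ends of $J_n$. Their remaining component is $\ell_n+T_n/2$. On $E_n$ each $\operatorname{Re}\bar\beta_a$ is monotone, so it is bounded below by the smaller of its endpoint values. Since $T_{n-1}\ge T_n/\sqrt2$ for $n\ge1$, and $\operatorname{Re}\beta_0^L\ge L-C$, these values are at least $T_n/4$.

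*Jumps.* By Lemma 2, at either end of $J_n$ the adjacent models differ by at most $M_n^Ce^{-T_n}\le\varepsilon_n$ in the norm $\|\cdot\|_{4R}$.

### 6.2 The exact solution

Fix $n_*$, and prescribe $Y=\bar Y$ at the right end of $J_{n_*}$. Apply Lemma 4 backwards, one interval at a time, starting at radius $4R$. The total loss of radius is at most $2R\sum M_n^{-1}\le R$.

Let $e_n$ be $\varepsilon_n$ plus the error at the right end of $J_n$. By (12), the error on $E_n\cup J_n$ is at most $M_n^{3C_0}e_n$, and

$$e_{n-1}\le2\varepsilon_{n-1}+M_n^{3C_0}e_n.$$

Downward induction and (18) give, on $E_n\cup J_n$,

$$\|Y-\bar Y\|_{3R}\le2\sum_{j\ge n}(M_n\cdots M_j)^{3C_0}\varepsilon_j\le\sum_{j\ge n}M_j^{-1}e^{-T_j/3}\le e^{-T_n/3}.\tag{19}$$

The same bounds verify the smallness hypothesis of Lemma 4 at each step.

The estimate is independent of $n_*$, and (E) bounds the time derivatives on smaller polydiscs. By the Arzelà–Ascoli theorem, a subsequence converges locally uniformly as $n_*\to\infty$. The limit solves (E) on $[0,\infty)\times\Omega_{3R}$ and satisfies (19). It is holomorphic in $x$, real for real $x$, and smooth in $t$.

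On $E_n$ the model satisfies $\mathcal H^0=\mathcal M^0=0$. So (19) gives $\|(\mathcal H,\mathcal M)\|_{2R}\le M_n^Ce^{-T_n/3}$ there. The proof of (13) applies to the limiting solution. Together with (18), it gives

$$\|(\mathcal H,\mathcal M)(t)\|_R\le e^{-T_n/4}\qquad\text{for all }t\le\min E_n.$$

Letting $n\to\infty$ shows that the constraints vanish. Hence $\mathbf g$ is a vacuum metric on $[0,\infty)\times U$, where $U=(-R,R)^3$.

### 6.3 Oscillation, curvature and causality

Statement (1) follows from (19), (8) and (18), because $k/\operatorname{tr}k=K/\operatorname{tr}K$ and the orthonormal matrix of $K$ is symmetric.

For (2), the Kretschmann scalar is $\mathrm{Kr}=8(|\mathsf E|^2-|\mathsf B|^2)$. By the Gauss and Codazzi equations,

$$\mathsf E=g^{-1}\mathrm{Ric}_g+(\operatorname{tr}k)k-k^2,$$

and $\mathsf B$ is, up to sign, the covariant curl of $k$. By the weight count in Lemma 1, every term in the orthonormal components of $D^2\mathrm{Ric}_g$ and $D^2\mathsf B$ has a factor $z_a$ or $\sqrt{z_az_b}$. On $E_n\times U$ we therefore have

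$$D^4\,\mathrm{Kr}=8\sum_a v_{n,a}^2(\operatorname{tr}K_n-v_{n,a})^2+O(M_n^Ce^{-T_n/3})\ge\lambda_n^4.\tag{20}$$

Since $D^4\le Ce^{-3T_n}$ there, statement (2) follows.

For (3), on $E_n\cup J_n$ we have $N=\nu\sqrt{z_1z_2z_3}\le M_n^C\varepsilon_n$. By (6), a causal curve satisfies $|dx/dt|\le M_n^C\varepsilon_n^{1/2}$ there. Integrate, sum over the stages, and use (18).

### 6.4 Absence of Killing fields

Every slice carries analytic Cauchy data. By the Cauchy–Kovalevskaya theorem and local uniqueness for the vacuum equations, $\mathbf g$ is analytic in normal coordinates. On a connected, simply connected analytic pseudo-Riemannian manifold, every germ of a Killing field extends globally [18]. It therefore suffices to consider a Killing field $Z$ on all of $(0,\infty)\times U$.

*An invariant hypersurface.* Put $s=e^{-2L}$. On $[0,\frac14]\times U$ we have $\nu=1/(2\lambda_0)$ and

$$\mathbf g=s\,(-s^2\hat N^2dt^2+\hat g).$$

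By (19) and (E), $\hat N$ and $\hat g$ converge smoothly to nondegenerate limits as $L\to\infty$, and $K\to K_0$. By the computation in (20), $s^6\mathrm{Kr}$ converges smoothly to a positive constant times

$$\exp\Big(4\sum_a(\beta_{0,a}+\nu tv_{0,a})\Big).$$

This function has positive $t$-derivative. So the level set $\Sigma$ of $\mathrm{Kr}$ through $(\frac18,0)$ is a graph over a fixed neighbourhood of $0$, and the graph function converges smoothly.

For large $L$ the hypersurface $\Sigma$ is spacelike, with induced metric $s(\hat g+O(s^2))$. The unit normal to its $t$-translates is $s^{-3/2}\hat N^{-1}(\partial_t+O(s^2))$. Its second fundamental form is thus $-\frac12s^{-1/2}(\hat N^{-1}\partial_t\hat g+O(s^2))$. Consequently the endomorphism-valued density

$$K_\Sigma=\sqrt{\det g_\Sigma}\;k_\Sigma$$

converges smoothly to $K_0$. The field $Z$ is tangent to $\Sigma$ and preserves $K_\Sigma$.

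*Three scalar invariants.* Let $K$ be an endomorphism-valued density near $K_0$. Define the volume form $\mathrm{vol}=(\operatorname{tr}K/\operatorname{tr}K_0)\,d^3x$, where $\operatorname{tr}K_0$ is treated as a fixed number.

Let $\alpha^1,\alpha^2$ be eigencovectors for the two smallest eigenvalues, normalized by $\alpha^a\wedge d\alpha^a=\pm\mathrm{vol}$. By (15) this is possible for small $\lambda_0$, and it determines them up to sign. Define a vector field $\xi$ by $\iota_\xi\mathrm{vol}=\alpha^1\wedge\alpha^2$, and put

$$I_j=\xi^{\,j}(\operatorname{div}_{\mathrm{vol}}\xi),\qquad j=0,1,2,$$

where $\xi^{\,j}$ denotes $j$-fold differentiation along $\xi$. Any vector field preserving $K$ annihilates these functions.

For $K=K_0$, formula (15) gives

$$\xi=\pm\frac{\tilde f-f}{\sqrt{\partial_3f\,\partial_3\tilde f}}\,\partial_3=\pm(v_{0,2}-v_{0,1})\big(F+O(\lambda_0)\big)\partial_3.$$

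The hypothesis in (4) therefore implies $dI_0\wedge dI_1\wedge dI_2\ne0$ at $0$, for small $\lambda_0$. The same then holds for $K_\Sigma$ when $L$ is large.

So $Z$ vanishes on an open part of $\Sigma$. Its covariant derivative there is antisymmetric and vanishes on a hyperplane, so it is zero. A Killing field with vanishing 1-jet at a point is zero. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 2

**(a)** In (E) and the constraints, replace $z_b$ by $s_b^2e^{-2\beta_b}$ for $b=2,3$. At $s=0$ we obtain the bounce system, which Lemma 2 solves together with its constraints.

We first solve the full constraints on the slice $t=1$. Keep $\beta,\theta,\kappa_{13},\kappa_{23}$ equal to their values in the bounce. Take $\pi_1,\pi_2,\pi_3,\kappa_{12}$ as unknowns; the $\pi_a$ determine the $v_a$.

The function $\mathcal H$ contains no derivatives of these unknowns, and $\partial\mathcal H/\partial\pi_1=-2\bar v_1\neq0$ at the bounce. The implicit function theorem eliminates $\pi_1$. At $s=0$ the result does not depend on $\kappa_{12}$.

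By (5), at $s=0$ the principal parts of $\mathcal M(X_2)$, $\mathcal M(X_3)$ and $\mathcal M(X_1)$ are

$$X_2\pi_2,\qquad X_3\pi_3,\qquad \bar z_1X_2\kappa_{12}+X_1\pi_1.$$

This system is triangular in $(\pi_2,\pi_3,\kappa_{12})$. So any plane through $0$ transverse to both $X_2$ and $X_3$ is noncharacteristic.

Prescribe the values of the bounce on such a plane. The Cauchy–Kovalevskaya theorem with parameters gives a solution of the constraints that is analytic in $(x,s_2^2,s_3^2)$. By uniqueness, it equals the bounce at $s=0$.

Choose $R$ so small that these data and the bounce are holomorphic on $\Omega_{6R}$ and the sign conditions hold there. This choice is independent of $J$. Enlarge $J$ to contain $t=1$.

On $J$ the model has finite size, both propagators of $\Lambda$ are bounded, and the defect and the error in the data are $O(|s|^2)$. Apply Lemma 4 and the remarks after it in both directions from $t=1$. We obtain a solution that is holomorphic in $(s_2^2,s_3^2)$ and equals the bounce at $s=0$. Its constraints vanish by (13).

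**(b)** At the point $x=0$, define numbers $q_n(0)$ and $h_n(0)$ by (17). Let $q_{n_*}$ be the constant function $q_{n_*}(0)$. Define functions backwards by

$$q_n=q_{n+1}-h_nv_n/\lambda_n.$$

Here $h_0=1$, and for $n\ge1$ the function $h_n$ is determined by $q_{n,i_{n-1}}=0$. This is possible because $v_{n,i_{n-1}}=\lambda_{n-1}\ne0$. At $x=0$ these functions take the values already defined.

The triples $(\beta_n+Lq_n,\theta_n,v_n)$ are related by (9). The last is a Kasner datum, because $q_{n_*}$ is constant. By the remark after Lemma 2, all of them are Kasner data.

Choose $R$ so small that each of the finitely many functions

$$h_n,\qquad \lambda_n,\qquad v_{n,a},\qquad v_{n,a}+v_{n,b}\ \ (a\ne b),\qquad q_{n,b}\ \ (b\neq i_{n-1})$$

is close, in ratio, to its nonzero real value at $0$ throughout $\Omega_{6R}$.

Build the chain $E_0,J_0,\dots,J_{n_*-1}$ as in Section 6.1, with $T_n=\sqrt L$ for $n\ge0$. For large $L$ the function $\nu$ has small argument. The sign conditions therefore hold, and each $\operatorname{Re}\bar\beta_a$ is monotone on $E_n$. The models have size $L^C$, and their defects and jumps are at most $e^{-\sqrt L/2}$.

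The last bounce is of the form in part (a), with constant parameters $s_b=e^{-Lq_{n_*,b}}$. Its defect is $O(e^{-cL})$ for some $c>0$. Correct the constraints at its time $t=1$ as in (a), shrinking $R$ if necessary, independently of $L$. This changes the data by $O(e^{-cL})$.

On this interval $\Lambda$ is bounded independently of $L$. So Lemma 4 applies in both directions with $M=e^{C\sqrt L}$, and the error is $O(e^{-cL/2})$.

Now apply Lemma 4 backwards through the finitely many earlier intervals, with $M=L^C$. The total error is $O(L^{C'}e^{-\sqrt L/2})$, and the constraints vanish by (13). ∎

## References

1. V. A. Belinskii, I. M. Khalatnikov, E. M. Lifshitz, Adv. Phys. 19 (1970), 525–573; Adv. Phys. 31 (1982), 639–667.
2. M. Reiterer, E. Trubowitz, *Filtered expansions in general relativity I*, arXiv:1905.09026.
3. M. Reiterer, E. Trubowitz, *Filtered expansions in general relativity II*, arXiv:2005.03390.
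4. H. Ringström, *The Bianchi IX attractor*, Ann. Henri Poincaré 2 (2001).
5. F. Béguin, *Aperiodic oscillatory asymptotic behavior for some Bianchi spacetimes*, Class. Quantum Grav. 27 (2010), 185005.
6. S. Liebscher, J. Härterich, K. Webster, M. Georgi, *Ancient dynamics in Bianchi models: approach to periodic cycles*, Comm. Math. Phys. 305 (2011).
7. M. Reiterer, E. Trubowitz, *The BKL conjectures for spatially homogeneous spacetimes*, arXiv:1005.4908.
8. B. Brehm, *Bianchi VIII and IX vacuum cosmologies: almost every solution forms particle horizons and converges to the Mixmaster attractor*, arXiv:1606.08058.
9. F. Béguin, T. Dutilleul, *Chaotic dynamics of spatially homogeneous spacetimes*, Comm. Math. Phys. 399 (2023).
10. B. K. Berger, V. Moncrief, *Exact U(1) symmetric cosmologies with local Mixmaster dynamics*, arXiv:gr-qc/0001083.
11. W. Li, *BKL bounces outside homogeneity: Gowdy symmetric spacetimes*, arXiv:2408.12427.
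12. P. Klinger, *A new class of asymptotically non-chaotic vacuum singularities*, Ann. Physics 363 (2015).
13. G. Fournodavlos, J. Luk, *Asymptotically Kasner-like singularities*, Amer. J. Math. 145 (2023).
14. O. Petersen, *The linear instability of Kasner spacetimes*, arXiv:2609.20809.
15. T. Damour, M. Henneaux, H. Nicolai, *Cosmological billiards*, Class. Quantum Grav. 20 (2003), R145.
16. T. Damour, S. de Buyl, *Describing general cosmological singularities in Iwasawa variables*, arXiv:0710.5692.
17. T. Nishida, *A note on a theorem of Nirenberg*, J. Differential Geom. 12 (1977).
18. K. Nomizu, *On local and global existence of Killing vector fields*, Ann. of Math. 72 (1960). For indefinite signature, see P. T. Chruściel, *On rigidity of analytic black holes*, Comm. Math. Phys. 189 (1997).
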